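\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[Finite energy solutions of the semigeostrophic equations]{Finite energy solutions of the semigeostrophic equations with free upper boundary: global existence and the Onsager threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that finite kinetic energy is the critical regularity for Eulerian solutions of the 3-d incompressible semigeostrophic system with free upper boundary, and that global solutions exist in this class. Over a uniformly convex basin we construct global weak Eulerian solutions with velocity in $L^\infty_tL^2_x$, for all compactly supported dual data which are bounded layer by layer. Over any convex basin, and with no assumption on the regularity of the dual measure, every weak Eulerian solution with velocity in $L^1_tL^2_x$ is renormalized, conserves the geostrophic energy, and solves the dual and Lagrangian equations. Conservation fails for velocities in $L^\infty_tL^{2,\infty}_x$. Weak-strong uniqueness follows, and the existence and conservation theorems also hold with a rigid boundary.
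\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The semigeostrophic system (SG below) describes rotation-dominated flows of the atmosphere and the ocean, including the formation of fronts. Its existence theory was first developed in dual variables. Benamou and Brenier \cite{BB} treated a fixed domain, and Cullen and Gangbo \cite{CG} a homogeneous fluid with a free surface. The stratified free surface problem was solved in \cite{CGKP,Ch,CKPW}. In physical variables, Cullen and Feldman \cite{CF} constructed Lagrangian solutions, and Feldman and Tudorascu \cite{FT1} relaxed this notion to allow singular data. Cheng \cite{Ch} carried both notions over to a free upper boundary. These constructions do not provide a velocity field.

Global Eulerian solutions were obtained by Ambrosio, Colombo, De Philippis and Figalli, on the 2-d torus \cite{ACDF1} and in a fixed convex 3-d domain \cite{ACDF2}. Their proofs rest on the Sobolev regularity theory of \cite{DF}. In \cite{ACDF2} the dual density must be locally bounded below on all of $\R^3$, the compactly supported case is left open, and the velocity is only locally integrable. More recent work gives H\"older estimates for the time derivative of the potential on the 3-d torus \cite{CGLWZ}, and local bounds for the velocity of 2-d rotating waves \cite{MS}.

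This leaves two basic questions about the physical system. Does the fluid have finite kinetic energy? Conversely, does a weak Eulerian solution obey the conservation laws from which the dual formulation was derived? We find that the same space, $L^2$, answers both.

Let $\Omega_2\subset\R^2$ be bounded, open and convex. Write $x'=(x_1,x_2)$ and $q(x)=\frac12|x'|^2$. The fluid fills
\[
\Omega_h=\{x:\ x'\in\Omega_2,\ 0<x_3<h(t,x')\}.
\]
If $p$ is the pressure and $P=p+q$, then $-\partial_3P$ is the fluid density, and SG reads
\begin{equation}\label{sg}
(\partial_t+\bu\cdot\nabla)\nabla P=J(\nabla P-x),\qquad \nabla\cdot\bu=0\quad\text{in }\Omega_h,\qquad
J=\begin{pmatrix}0&-1&0\\1&0&0\\0&0&0\end{pmatrix}.
\end{equation}
The velocity $\bu$ is tangent to the bottom and to the lateral wall. On the free surface,
\begin{equation}\label{bc}
P=q,\qquad \partial_th+\bu'\cdot\nabla h=\bu_3 .
\end{equation}
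Cullen's stability principle requires $P$ to be convex in $x$. The geostrophic energy is
\begin{equation}\label{energy}
E=\int_{\Omega_h}c(x,\nabla P)\,dx,\qquad c(x,y)=\tfrac12|x'-y'|^2-x_3y_3 .
\end{equation}
It involves the geostrophic wind and gives no control of $\bu$. The dual measure $\nu$ is the image of Lebesgue measure on $\Omega_h$ under $\nabla P$. We prove the following.

\begin{enumerate}
\item[(A)] \emph{Existence} (Theorem \ref{exist}). Let $\Omega_2$ be uniformly convex. Let $\nu_0$ be compactly supported in $\{y_3<0\}$, with $\nu_0\le\mathcal L^2\otimes m$ for a finite measure $m$ in the variable $y_3$. Then there is a global weak Eulerian solution with
\[
\int_{\Omega_h}|\bu|^2dx+\int_{\Omega_2}|\partial_th|^2dx'\le C_T\,(1+m(\R))\qquad\text{for a.e. }t\le T .
\]
\item[(B)] \emph{Conservation} (Theorem \ref{rigid}). Every weak Eulerian solution with $\bu\in L^1_tL^2_x$ is renormalized, conserves $E$, solves the dual equation, and is a superposition of particle paths. Here $\Omega_2$ is any convex basin and $\nu$ may be singular.
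\item[(C)] \emph{Sharpness} (Theorem \ref{sharp}). There is a weak Eulerian solution with $\bu\in L^\infty_tL^{2,\infty}_x$ which does not conserve $E$.
\end{enumerate}
Thus (B) and (C) form an Onsager type dichotomy for SG, and by (A) global solutions exist on its conservative side. Fronts and dry regions are allowed throughout.

The estimate in (A) does not use regularity theory for the Monge--Amp\`ere equation. Formally, $v=\bu-Jx$ is divergence free and $D^2P\,v+Jx$ is a gradient. So the antisymmetric part of $D^2P\,\nabla v$ equals $-J$, which gives
\[
\partial_i\partial_j(v_iv_j)=\tr\big((\nabla v)^2\big)\ge-2\,\frac{\partial_{33}P}{\det D^2P}.
\]
The right hand side is integrable under our hypothesis, and a positive concave test function produces $\int|v|^2$. We prove a finite difference form of this inequality by following the midpoint of the two positions of a particle during one time step. The midpoint argument adapts McCann's displacement convexity \cite{Mc}, in the form along generalized geodesics of \cite[Chapter 9]{AGS}. It survives the Coriolis force because adding an antisymmetric matrix to a positive one increases the determinant.

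In (B) the velocity has no derivatives and $\nabla P$ is only bounded and of bounded variation, so the commutator estimates of \cite{DL,CET} do not apply. For general transported quantities the chain rule fails even with bounded velocities \cite{CGSW}. We write the commutator along the heat flow, as in \cite{AT}. Modulo a gradient it consists of wedge products, and convexity bounds these by the second Hessian measure of \cite{TW}.

Here is some notation. We put $\Omega_\infty=\Omega_2\times(0,\infty)$, $\Omega_H=\Omega_2\times(0,H)$ and $r=\sup_{\Omega_2}|x'|$. We write $\sigma_h$ for the indicator function of $\Omega_h$, and we identify absolutely continuous measures with their densities. For $D\ge r$ and $0<\delta\le1$ we let
\[
\Lambda=\{y\in\R^3:\ |y'|\le D,\ -1/\delta\le y_3\le-\delta\}.
\]
We call $\Omega_2$ \emph{uniformly convex} if there is $R_0$ such that, for each unit vector $e$, some $x_e\in\overline\Omega_2$ satisfies $\Omega_2\subset B(x_e-R_0e,R_0)$. This holds for $C^2$ domains with positive curvature.

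The plan of the paper is as follows. In section 2 we study one step of an explicit scheme and prove the velocity estimate. In section 3 we define weak Eulerian solutions and prove (A). In section 4 we prove (B), weak-strong uniqueness, and (C). The appendix treats a rigid boundary.

\section{The study of one time step}

In this section $C$ depends only on $\Omega_2$, $D$ and $\delta$.

\subsection{Stable states}
Let $P:\R^3\to\R$ be convex with $\partial P(\R^3)\subset\Lambda$. For each $x'$ there is a unique $k(x')\in\R$ with $P(x',k(x'))=q(x)$. On $\{|x'|\le r\}$ the function $k$ is Lipschitz with constant $(D+r)/\delta$. With $h=\max(k,0)$ we have $\Omega_h=\{x\in\Omega_\infty:P>q\}$.

\begin{defn}
Such a function $P$ is a \emph{state} if $|\Omega_h|=1$. Its \emph{dual measure} is $\nu=\nabla P_\sharp\sigma_h$. Two states are identified if they have the same $h$ on $\Omega_2$ and agree on $\Omega_h$.
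\end{defn}

Every state satisfies $h\le H:=|\Omega_2|^{-1}+2r(D+r)/\delta$ on $\Omega_2$.

Let $P,\bar P$ be states, and let $X,\bar X$ be random points with laws $\sigma_h,\sigma_{\bar h}$. Put $Y=\nabla P(X)$ and $\bar Y=\nabla\bar P(\bar X)$. Expanding the right hand side shows that
\begin{equation}\label{mono}
\begin{split}
\E\big[(Y-\bar Y)\cdot(X-\bar X)\big]={}&\E\big[\bar P(X)-\bar P(\bar X)-\bar Y\cdot(X-\bar X)\big]\\
&+\E\big[P(\bar X)-P(X)-Y\cdot(\bar X-X)\big]\\
&+\int(P-\bar P)(\sigma_h-\sigma_{\bar h})\,dx .
\end{split}
\end{equation}
The three terms on the right are nonnegative. The last integrand is strictly positive on the symmetric difference of $\Omega_h$ and $\Omega_{\bar h}$.

The next lemma is essentially contained in \cite[Section 2.1]{Ch}.

\begin{lem}\label{static}
$(i)$ Every probability measure on $\Lambda$ is the dual measure of exactly one state.

$(ii)$ If $\nu^n\to\nu$ narrowly on $\Lambda$, then $h^n\to h$ uniformly on $\Omega_2$. Moreover $\sigma_{h^n}\beta(\nabla P^n)\to\sigma_h\beta(\nabla P)$ in $L^2(\R^3)$ for every continuous $\beta$.
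\end{lem}

\begin{proof}
We quote the existence statement from \cite[Section 2.1]{Ch}, where the state is found by maximizing the dual geostrophic functional.

If $P$ and $\bar P$ have the same dual measure, we can couple $X$ and $\bar X$ so that $Y=\bar Y$. Then all terms in \eqref{mono} vanish. The last term gives $h=\bar h$. The first gives $Y\in\partial\bar P(X)$ almost surely, so $\nabla P=\nabla\bar P$ a.e.\ in $\Omega_h$. Both functions equal $q$ on the free surface, hence they agree on $\Omega_h$.

In $(ii)$, the $P^n$ are equi-Lipschitz and each equals $q$ somewhere in $\overline\Omega_H$. Along a subsequence they converge locally uniformly. Then the heights converge uniformly and the gradients converge a.e. The limit is a state with dual measure $\nu$, and we conclude by uniqueness.
\end{proof}

For a state $P$ put
\[
R(y)=\max_{x\in\overline\Omega_H}\big(x\cdot y-P(x)\big).
\]
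Then $\partial R(\R^3)\subset\overline\Omega_H$, and $x\in\partial R(\nabla P(x))$ whenever $P$ is differentiable at $x\in\Omega_h$. Call $x\in\Omega_h$ \emph{regular} if $P$ is twice differentiable at $x$ and $R$ is twice differentiable at $\nabla P(x)$, in the sense of Alexandrov. At a regular point,
\[
\nabla R(\nabla P(x))=x,\qquad D^2R(\nabla P(x))=D^2P(x)^{-1}.
\]
If $\nu$ is absolutely continuous, then a.e.\ point of $\Omega_h$ is regular, and $\nabla R_\sharp\nu=\sigma_h$.

We use two standard facts.
\begin{enumerate}
\item[(F1)] Suppose a convex function $f$ is differentiable at $z_1$ and $z_2$, and that $(\nabla f(z_1)-\nabla f(z_2))\cdot(z_1-z_2)=0$. Then $\nabla f(z_1)=\nabla f(z_2)$.
\item[(F2)] Let $\mathcal E$ be a Borel set of full measure in an open subset of $\R^3$. Let $f:\mathcal E\to\R^3$ be injective, and differentiable relative to $\mathcal E$ at each point. Then $\int_{\mathcal E}g(f)|\det Df|=\int_{f(\mathcal E)}g$ for Borel $g\ge0$. See \cite[3.1.8 and 3.2.5]{Fe}.
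\end{enumerate}

\subsection{The time step}
Let $P$ be a state whose dual measure has a density satisfying
\begin{equation}\label{layer}
\nu(y)\le m(y_3),\qquad M:=\int_\R m(y_3)\,dy_3<\infty .
\end{equation}
For $0<\tau\le1$ define
\[
\Gamma(y)=e^{\tau J}\big(y-\tau J\nabla R(y)\big),\qquad \nu^+=\Gamma_\sharp\nu .
\]
The map $\Gamma$ preserves $y_3$ and increases $|y'|$ by at most $\tau r$. Below, $D^2_{y'}R$ is the upper left $2\times2$ block of $D^2R$.

\begin{lem}\label{dens}
We have $\nu^+(y)\le m(y_3)$. Moreover
\begin{equation}\label{defect}
\int_{\Omega_h}\frac{\partial_{33}P}{\det D^2P}\,dx\le|\Omega_2|\,M .
\end{equation}
\end{lem}

\begin{proof}
We work on the set where $R$ is twice differentiable. Suppose $\Gamma(y)=\Gamma(\tilde y)$. Then
\[
y-\tilde y=\tau J\big(\nabla R(y)-\nabla R(\tilde y)\big),
\]
which is orthogonal to $\nabla R(y)-\nabla R(\tilde y)$. By (F1) the two gradients agree, so $y=\tilde y$. Thus $\Gamma$ is injective. Also $\det D\Gamma=1+\tau^2\det D^2_{y'}R\ge1$. By (F2), for every Borel set $U$,
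\[
\nu^+(U)\le\int_{\Gamma^{-1}(U)}m(\Gamma_3(y))\det D\Gamma\,dy\le\int_Um(y_3)\,dy .
\]

By Cramer's rule, the integrand in \eqref{defect} equals $\det D^2_{y'}R(\nabla P(x))$. So the integral is at most
\[
\int_\R m(y_3)\int_{\R^2}\det D^2_{y'}R(y',y_3)\,dy'\,dy_3 .
\]
The inner integral is at most $|\Omega_2|$, because $R(\cdot,y_3)$ is convex with subgradients in $\overline\Omega_2$.
\end{proof}

Take $D$ so large that $\Lambda$ also carries $\nu^+$. Let $P^+$ be the state with dual measure $\nu^+$, with associated functions $k^+,h^+,R^+$. Define
\[
F=\nabla R^+\circ\Gamma\circ\nabla P .
\]
Then
\begin{equation}\label{step}
F_\sharp\sigma_h=\sigma_{h^+},\qquad \nabla P^+(F(x))=e^{\tau J}\big(\nabla P(x)-\tau Jx\big)\quad\text{for a.e. }x\in\Omega_h .
\end{equation}

\subsection{The velocity estimate}

\begin{prop}\label{key}
If $\Omega_2$ is uniformly convex, then
\[
\int_{\Omega_h}|F(x)-x|^2dx+\int_{\Omega_2}|h^+-h|^2dx'\le C\tau^2(1+M).
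\]
\end{prop}

\begin{proof}
Let $\mathcal E\subset\Omega_h$ be a Borel set of full measure on which $x$ is regular for $P$, $F(x)$ is regular for $P^+$, and the second identity in \eqref{step} holds. The map $F$ is injective on $\mathcal E$, since $\nabla P^+\circ F=\Gamma\circ\nabla P$ is.

Let $Q=e^{\tau J/2}$. For $x\in\mathcal E$ write $z=F(x)$ and
\[
a=Qx,\qquad b=Q^{-1}z,\qquad w=\tfrac12(a+b),\qquad \xi=Q\nabla P(x),\qquad\eta=Q^{-1}\nabla P^+(z).
\]
Then $\xi$ is the gradient of $P\circ Q^{-1}$ at $a$, and $\eta$ is the gradient of $P^+\circ Q$ at $b$. By \eqref{step},
\begin{equation}\label{rot}
\eta=\xi-\tau Ja .
\end{equation}

\smallskip
\emph{Step 1: the map $x\mapsto w$ is injective.}
Suppose two points of $\mathcal E$ give the same $w$, and let $[\,\cdot\,]$ denote the difference between the values at these points. Then $[b]=-[a]$. By monotonicity and \eqref{rot},
\[
0\le[\eta]\cdot[b]=-\big([\xi]-\tau J[a]\big)\cdot[a]=-[\xi]\cdot[a]\le0 .
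\]
So $[\xi]=0$ by (F1). The two points coincide, since $\nabla P$ is injective on regular points.

\smallskip
\emph{Step 2: its Jacobian is almost one or larger.}
Consider the positive definite matrices
\[
B=Q\,D^2P(x)\,Q^{-1},\qquad A=Q^{-1}D^2P^+(z)\,Q .
\]
As a function of $a$, the point $b$ has derivative $A^{-1}(B-\tau J)$. For every symmetric $3\times3$ matrix $S$ and every $\lambda\in\R$,
\begin{equation}\label{det}
\det(S+\lambda J)=\det S+\lambda^2S_{33}.
\end{equation}
For Borel $U\subset\mathcal E$, (F2) and \eqref{step} give
\[
\int_U|\det DF|=|F(U)|\ge\sigma_{h^+}(F(U))=|U| .
\]
Hence $|\det DF|\ge1$ a.e., that is, $\det A\le\det B+\tau^2B_{33}$. Let $j$ be the Jacobian of $x\mapsto w$. By \eqref{det} and the concavity of $\log\det$,
\[
j=\frac{\det\frac12(A+B-\tau J)}{\det A}\ge\frac{\det\frac12(A+B)}{\det A}\ge\Big(\frac{\det B}{\det A}\Big)^{1/2}\ge1-\frac{\tau^2}{2}\,\frac{B_{33}}{\det B}.
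\]
Since $B_{33}=\partial_{33}P$ and $\det B=\det D^2P$, \eqref{defect} yields
\begin{equation}\label{jac}
\int_{\mathcal E}(1-j)_+\,dx\le\tfrac12\tau^2|\Omega_2|M .
\end{equation}

\smallskip
\emph{Step 3: its image lies almost under the mean surface.}
Put $\bar h=\frac12(h+h^+)$. We claim that
\begin{equation}\label{image}
|w(\mathcal E)\setminus\Omega_{\bar h}|\le C\tau^2 .
\end{equation}
Clearly $|w'|\le r$ and $0<w_3\le H$.

Fix a unit vector $e\in\R^2$ and let $o=x_e-R_0e$. Both $x'$ and $z'$ lie in $B(o,R_0)$, so $w'\in B(\cos(\tau/2)\,o,R_0)$. Therefore
\[
e\cdot w'\le e\cdot x_e+\tfrac18(r+R_0)\tau^2 .
\]
As $e$ is arbitrary, $\dist(w',\Omega_2)\le C\tau^2$.

Next write $Y=\nabla P(x)$, $Z=\nabla P^+(z)$ and $d=|z'-x'|$. We have $Z_3=Y_3\le-\delta$ and $|Z-Y|\le C\tau$. Also
\[
w_3=\tfrac12(x_3+z_3),\qquad\big|w'-\tfrac12(x'+z')\big|\le C(\tau d+\tau^2).
\]
Evaluate the tangent plane of $P$ at $x$ at the point $(w',k(w'))$. Evaluate the tangent plane of $P^+$ at $z$ at the point $(w',k^+(w'))$. Since $P(x)>q(x)$ and $P^+(z)>q(z)$, convexity gives
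\begin{align*}
q(w)&\ge q(x)+Y'\cdot(w'-x')+Y_3\,(k(w')-x_3),\\
q(w)&\ge q(z)+Z'\cdot(w'-z')+Y_3\,(k^+(w')-z_3).
\end{align*}
We add these inequalities and use
\begin{gather*}
q(x)+q(z)-2q(w)=\tfrac14|a'-b'|^2\ge\tfrac18d^2-C\tau^2,\\
Y'\cdot(w'-x')+Z'\cdot(w'-z')=(Y'+Z')\cdot\Big(w'-\frac{x'+z'}2\Big)+(Y'-Z')\cdot\frac{z'-x'}2 .
\end{gather*}
The result is
\[
|Y_3|\,\big(k(w')+k^+(w')-2w_3\big)\ge\tfrac18d^2-C(\tau d+\tau^2)\ge-C\tau^2 .
\]
So $w_3\le\bar h(w')+C\tau^2$ whenever $w'\in\Omega_2$. Together with the bound on $\dist(w',\Omega_2)$, this proves \eqref{image}.

\smallskip
\emph{Step 4: conclusion.}
Let
\[
\phi(x)=r^2+4H^2-|x-2He_3|^2 .
\]
On the cylinder $\{|x'|\le r,\ 0\le x_3\le H\}$ we have $0\le\phi\le C$ and $\partial_3\phi\ge2H$. Since $\phi$ is invariant under $Q$, the parallelogram law gives
\[
\phi(w)=\tfrac12\phi(x)+\tfrac12\phi(z)+\tfrac14|a-b|^2 .
\]
Integrating, and using $F_\sharp\sigma_h=\sigma_{h^+}$, we get
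\begin{equation}\label{par}
\frac14\int_{\mathcal E}|a-b|^2dx=\int_{\mathcal E}\phi(w)\,dx-\frac12\int_{\Omega_h}\phi-\frac12\int_{\Omega_{h^+}}\phi .
\end{equation}
By Step 1, (F2), \eqref{jac} and \eqref{image},
\[
\int_{\mathcal E}\phi(w)\,dx\le\int_{\mathcal E}\phi(w)\,j\,dx+C\int_{\mathcal E}(1-j)_+\,dx\le\int_{\Omega_{\bar h}}\phi+C\tau^2(1+M).
\]
The function $s\mapsto\int_0^s\phi(x',x_3)\,dx_3$ has second derivative at least $2H$ on $[0,H]$. Hence
\[
\int_{\Omega_{\bar h}}\phi\le\frac12\int_{\Omega_h}\phi+\frac12\int_{\Omega_{h^+}}\phi-\frac H4\int_{\Omega_2}|h^+-h|^2 .
\]
We insert the last two inequalities in \eqref{par}. Since $|z-x|\le|a-b|+\tau r$, the proposition follows.
\end{proof}

\section{Existence of finite energy Eulerian solutions}

\subsection{Basic definitions and main result}

\begin{defn}\label{weak}
Let $(P_t)_{0\le t\le T}$ be states, for a common $\Lambda$, whose dual measures $\nu_t$ are narrowly continuous in $t$. Let $\bu$ be an integrable vector field on $\{(t,x):x\in\Omega_{h_t}\}$. We call $(P,\bu,h)$ a \emph{weak Eulerian solution} if
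\begin{multline}\label{wf}
\int_0^T\!\!\int_{\Omega_{h_t}}\Big[\beta(\nabla P_t)\,(\partial_t\varphi+\bu\cdot\nabla\varphi)+\varphi\,\nabla\beta(\nabla P_t)\cdot J(\nabla P_t-x)\Big]dx\,dt\\
+\int_{\Omega_{h_0}}\beta(\nabla P_0)\,\varphi(0,x)\,dx=0
\end{multline}
for all $\varphi\in C_c^1([0,T)\times\R^3)$ and all \emph{affine} $\beta:\R^3\to\R$.

The solution is \emph{renormalized} if \eqref{wf} holds for all $\beta\in C^1(\R^3)$. It has \emph{finite energy} if $\int_0^T\|\bu_t\|_{L^2(\Omega_{h_t})}dt<\infty$. A \emph{global} solution is a solution on every $[0,T]$.
\end{defn}

The choices $\beta=1$ and $\beta=y_i$ give the integral identities in the definition of weak Eulerian solution in \cite[Section 3.1]{Ch}. The test functions need not vanish on $\partial\Omega_{h_t}$, so \eqref{wf} includes the condition on the fixed boundary and the kinematic condition in \eqref{bc}. By Lemma \ref{static}, $h_t$ is continuous in $t$ in the uniform norm, and $\sigma_{h_t}\nabla P_t$ is continuous in $L^2$.

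\begin{thm}\label{exist}
Let $\Omega_2$ be uniformly convex. Let $P_0$ be a state with $\nu_0\le\mathcal L^2\otimes m$, where $m$ is a Borel measure on $\R$ of finite mass $M$. Then there is a global renormalized weak Eulerian solution with initial state $P_0$. It satisfies $\nu_t\le\mathcal L^2\otimes m$ for all $t$, and
\begin{equation}\label{kin}
\int_{\Omega_{h_t}}|\bu_t|^2dx+\int_{\Omega_2}|\partial_th_t|^2dx'\le C(\Omega_2,D,\delta,T)\,(1+M)\quad\text{for a.e. }t\le T .
\end{equation}
\end{thm}

\begin{rem}
The hypothesis holds whenever $\nu_0$ has a bounded density. In particular it holds if the potential vorticity $\det D^2P_0$ is bounded below by a positive constant a.e.\ in $\Omega_{h_0}$. It also allows singular measures. An atom of $m$ corresponds to a homogeneous layer of fluid, so the shallow water model of \cite{CG} and its multilayer versions are included.

Uniform convexity of the basin was used only in Step 3 of Proposition \ref{key}. We do not know whether finite energy solutions always exist over basins with straight sides.
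\end{rem}

\subsection{Proof of Theorem \ref{exist}}
Let $0<\tau\le1$. Let $\nu^{\tau,0}$ be the average of the translates of $\nu_0$ by $-se_3$, for $0\le s\le\tau$. It satisfies \eqref{layer} with the function $\tau^{-1}m([y_3,y_3+\tau])$, whose integral is $M$.

Define $\nu^{\tau,n+1}=(\nu^{\tau,n})^+$. Let $P^n,h^n,F^n$ be the corresponding states, heights and maps from section 2. By Lemma \ref{dens} the same bound \eqref{layer} holds for all $n$. For $n\tau\le T+1$, all these measures are carried by the set $\Lambda$ with parameters $D+r(T+1)$ and $\delta/2$.

For $n\tau\le t<(n+1)\tau$ put
\[
\nu^\tau_t=\nu^{\tau,n},\qquad P^\tau_t=P^n,\qquad h^\tau_t=h^n,\qquad \bu^\tau_t=\sigma_{h^n}\,\frac{F^n-\mathrm{id}}{\tau}.
\]
By Proposition \ref{key}, for $t\le T$,
\begin{equation}\label{disc}
\|\bu^\tau_t\|_{L^2}^2+\big\|(h^\tau_{t+\tau}-h^\tau_t)/\tau\big\|_{L^2}^2\le C(1+M).
\end{equation}

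Since $|\Gamma(y)-y|\le C\tau$, the $1$-Wasserstein distance between $\nu^\tau_t$ and $\nu^\tau_s$ is at most $C(|t-s|+\tau)$. By the Arzel\`a--Ascoli theorem and a diagonal argument, there is a sequence $\tau\to0$ along which $\nu^\tau_t\to\nu_t$ narrowly for every $t\ge0$. The limit is continuous in $t$, starts from $\nu_0$, and satisfies $\nu_t\le\mathcal L^2\otimes m$.

Let $P_t$ be the state with dual measure $\nu_t$. By Lemma \ref{static} and dominated convergence,
\begin{equation}\label{strong}
\sigma_{h^\tau}\beta(\nabla P^\tau)\to\sigma_h\beta(\nabla P)\quad\text{in }L^2((0,T)\times\R^3)
\end{equation}
for every continuous $\beta$. By \eqref{disc} we may also assume that $\bu^\tau\rightharpoonup\bu$ weakly-$*$ in $L^\infty(0,T;L^2(\R^3))$ for each $T$. Then $\bu=\sigma_h\bu$, and \eqref{kin} follows by lower semicontinuity.

It remains to verify \eqref{wf}. By approximation we may take $\beta$ and $\varphi$ of class $C^2$. Put $Y=\nabla P^n(x)$. By \eqref{step},
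\[
\nabla P^{n+1}(F^n(x))=Y+\tau J(Y-x)+O(\tau^2).
\]
Write $\varphi^n=\varphi(n\tau,\cdot)$. We change variables by $F^n$ and apply Taylor's formula:
\begin{multline*}
\int_{\Omega_{h^{n+1}}}\beta(\nabla P^{n+1})\varphi^{n+1}-\int_{\Omega_{h^n}}\beta(\nabla P^n)\varphi^n\\
=\tau\int_{\Omega_{h^n}}\Big[\beta(Y)(\partial_t\varphi+\bu^\tau\cdot\nabla\varphi)+\varphi\,\nabla\beta(Y)\cdot J(Y-x)\Big]_{t=n\tau}dx\\
+O\big(\tau^2+\tau^2\|\bu^\tau_{n\tau}\|_{L^2}^2\big).
\end{multline*}
Now sum over $n$. The left hand side telescopes, and the errors add up to $O(\tau)$ by \eqref{disc}. The term containing $\bu^\tau$ is the product of a weakly convergent sequence and the strongly convergent sequence \eqref{strong}. Letting $\tau\to0$ gives \eqref{wf}. \qed

\section{Conservation laws for finite energy solutions}

\subsection{Main results}
In this section $\Omega_2$ is any bounded open convex set, and the dual measures may be singular.

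\begin{thm}\label{rigid}
Every finite energy weak Eulerian solution is renormalized. Moreover:

$(i)$ The geostrophic energy \eqref{energy} is constant in time.

$(ii)$ The dual equation $\partial_t\nu+\nabla\cdot\big(\nu J(y-\bar\gamma_t(y))\big)=0$ holds. Here $\bar\gamma_t(y)$ is the mean of $x$ under $\sigma_{h_t}$, conditioned on $\nabla P_t(x)=y$.

$(iii)$ There is a random absolutely continuous path $(X_t,Y_t)$ such that, for every $t$, $X_t$ has law $\sigma_{h_t}$ and $Y_t=\nabla P_t(X_t)$ almost surely. Almost every path solves
\[
\dot X_t=\bu(t,X_t),\qquad \dot Y_t=J(Y_t-X_t).
\]
\end{thm}

In particular, the laws of $(X_0,X_t)$ form a relaxed Lagrangian solution in the sense of \cite[Section 4.1]{Ch}. The next statement carries the weak-strong uniqueness of Feldman and Tudorascu \cite{FT2} over to Eulerian solutions with a free surface.

\begin{cor}\label{ws}
Let $(P,\bu,h)$ and $(\bar P,\bar\bu,\bar h)$ be finite energy solutions with the same initial state. Suppose that, for some $\lambda>0$ and all $t$, the function $\bar P_t-\lambda q$ is convex on $\Omega_\infty$. Then $h_t=\bar h_t$, and $P_t=\bar P_t$ on $\Omega_{h_t}$, for all $t$.
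\end{cor}

\begin{thm}\label{sharp}
Over a suitable smooth uniformly convex basin there is a global weak Eulerian solution with $|\bu|\le C/|x'|$ whose geostrophic energy is not constant. Thus in Theorem \ref{rigid} the space $L^2$ cannot be replaced by $L^{2,\infty}$, or by $L^p$ with $p<2$.
\end{thm}

\subsection{A commutator estimate}
There is no time variable in this subsection. We write $G_s$ for the heat kernel of $\R^3$ and $f_s=G_s*f$.

We say that $\theta:\R^3\to\R^N$ belongs to the class $\mathcal C_L$ if
\[
\theta(x)=\Theta\big(x,\nabla\Psi_1(x),\nabla\Psi_2(x)\big)\quad\text{a.e.}
\]
Here $\Psi_1,\Psi_2$ are convex and $L$-Lipschitz on $\R^3$. The function $\Theta$ is smooth, satisfies $|\Theta|+|D\Theta|\le L$, and vanishes for $|x|\ge L$.

\begin{lem}\label{wedge}
Let $\theta\in\mathcal C_L$, with $\Psi_1,\Psi_2$ smooth. For $\alpha,s>0$ put
\[
K_{\alpha,s}(x)=\sum_{a,b=1}^N\iint G_\alpha(x-z)\,G_s(x-\tilde z)\,\big|\nabla\theta^a(z)\wedge\nabla\theta^b(\tilde z)\big|\,dz\,d\tilde z .
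\]
Then, with $C=C(L,N)$,
\[
\|K_{\alpha,s}\|_{L^2}\le C(\alpha s)^{-1/4},\qquad \big\|G_\alpha*|\nabla\theta|\big\|_{L^2}\le C\alpha^{-1/4}.
\]
\end{lem}

\begin{proof}
Let $\Psi=\Psi_1+\Psi_2+\sqrt{1+|x|^2}$ and $\mu=\chi_{B_L}D^2\Psi$. On $B_L$ we have $\mu\ge D^2\Psi_1+D^2\Psi_2+C^{-1}I$. For a matrix $S\ge0$ we have $|Se|^2\le(\tr S)\,e\cdot Se$. So the chain rule gives the matrix inequality
\begin{equation}\label{dom}
\nabla\theta^a\otimes\nabla\theta^a\le C(\tr\mu)\,\mu .
\end{equation}
Since $\Psi$ is convex and Lipschitz,
\[
\|\tr\mu\|_{L^1}\le C,\qquad 0\le\tr\mu_\alpha\le\Delta\Psi_\alpha\le C\alpha^{-1/2}.
\]
As $|\nabla\theta|\le C\tr\mu$, the second estimate of the lemma follows.

For symmetric matrices put
\[
\mathsf T(S)=(\tr S)I-S,\qquad\langle S,\tilde S\rangle=\tr\big(\mathsf T(S)\tilde S\big).
\]
This bilinear form is symmetric. It is nonnegative on pairs of nonnegative matrices, and hence monotone in each argument on such pairs. Also $\langle e\otimes e,f\otimes f\rangle=|e\wedge f|^2$. By \eqref{dom},
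\[
\big|\nabla\theta^a(z)\wedge\nabla\theta^b(\tilde z)\big|^2\le C\,\tr\mu(z)\,\tr\mu(\tilde z)\,\langle\mu(z),\mu(\tilde z)\rangle .
\]
The Cauchy--Schwarz inequality then gives
\[
K_{\alpha,s}^2\le C\,\tr\mu_\alpha\,\tr\mu_s\,\langle\mu_\alpha,\mu_s\rangle\le C(\alpha s)^{-1/2}\langle\mu_\alpha,\mu_s\rangle .
\]
Choose a cutoff function $\zeta\in C_c^\infty(B_{L+1})$ with $\zeta\ge\chi_{B_L}$. The rows of $\mathsf T(D^2f)$ are divergence free for every smooth $f$. Therefore
\begin{align*}
\int\langle\mu_\alpha,\mu_s\rangle=\int\langle\mu_{\alpha+s},\mu\rangle&\le\int\zeta\,\langle D^2\Psi_{\alpha+s},D^2\Psi\rangle\\
&=-\int\nabla\zeta\cdot\mathsf T(D^2\Psi_{\alpha+s})\nabla\Psi\le C\int_{B_{L+1}}\Delta\Psi_{\alpha+s}\le C .\qedhere
\end{align*}
\end{proof}

\begin{prop}\label{comm}
Let $\theta\in\mathcal C_L$, $\varphi\in C_c^1(\R^3)$ and $\Phi\in C^2(\R^N)$. Let $v\in L^2(\R^3;\R^3)$ be divergence free. For $0<s\le1$ put
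\[
V=\varphi\,\nabla\Phi(\theta_s),\qquad \mathcal D_s(v)=\int(v\cdot\nabla V_s)\cdot\theta\,dx-\int\Phi(\theta_s)\,v_s\cdot\nabla\varphi\,dx .
\]
Then
\begin{equation}\label{two}
|\mathcal D_s(v)|\le C\|v\|_{L^2},\qquad |\mathcal D_s(v)|\le Cs^{1/2}\|\nabla v\|_{L^\infty}.
\end{equation}
Here $C$ depends only on $L$, $N$, $\Phi$, $\|\varphi\|_{C^1}$ and the support of $\varphi$. Consequently $\mathcal D_s(v)\to0$ as $s\to0$.
\end{prop}

\begin{proof}
For fixed $s$, the quantity $\mathcal D_s(v)$ is continuous under a.e.\ convergence of $\theta$ within $\mathcal C_L$. After mollifying $\Psi_1$ and $\Psi_2$, we may therefore assume that they are smooth.

For $0\le\alpha\le s$ let $W=V_{s-\alpha}$ and
\[
g(\alpha)=\int(v_\alpha\cdot\nabla W)\cdot\theta_\alpha\,dx .
\]
Since $v_s$ is divergence free,
\[
g(s)=-\int\varphi\,v_s\cdot\nabla\big(\Phi(\theta_s)\big)=\int\Phi(\theta_s)\,v_s\cdot\nabla\varphi .
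\]
Thus $\mathcal D_s(v)=g(0)-g(s)$. We sum over repeated indices from now on. The heat equation and an integration by parts give
\begin{equation}\label{gp}
g'(\alpha)=2\int v_\alpha^i\,\partial_l\big(\partial_iW^a\,\partial_l\theta^a_\alpha\big)\,dx .
\end{equation}

By Lemma \ref{wedge}, $\|\nabla\theta_\alpha\|_{L^2}\le C\alpha^{-1/4}$ and $\|\nabla W\|_{L^2}\le\|\nabla V\|_{L^2}\le Cs^{-1/4}$. Moving $\partial_l$ onto $v_\alpha$ in \eqref{gp}, we get $|g'(\alpha)|\le C(\alpha s)^{-1/4}\|\nabla v\|_{L^\infty}$. This proves the second bound in \eqref{two}.

For the first bound, we subtract the gradient $\partial_i(\partial_lW^a\,\partial_l\theta^a_\alpha)$ in \eqref{gp}. This does not change the integral, because $v_\alpha$ is divergence free. We obtain $g'(\alpha)=2\int v_\alpha\cdot\omega$, where
\begin{align*}
\omega_i(x)&=\partial_iW^a\,\Delta\theta^a_\alpha-\partial_lW^a\,\partial_{il}\theta^a_\alpha\\
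&=\iint\partial_lG_\alpha(x-z)\,G_{s-\alpha}(x-\tilde z)\Big(\partial_l\theta^a(z)\,\partial_iV^a(\tilde z)-\partial_i\theta^a(z)\,\partial_lV^a(\tilde z)\Big)dz\,d\tilde z .
\end{align*}
The expression in parentheses is a component of $\nabla\theta^a(z)\wedge\nabla V^a(\tilde z)$. We have $|\nabla G_\alpha|\le C\alpha^{-1/2}G_{2\alpha}$ and
\[
\nabla V^a=\varphi\,\partial_{ab}\Phi(\theta_s)\,G_s*\nabla\theta^b+\partial_a\Phi(\theta_s)\,\nabla\varphi .
\]
Since $G_{s-\alpha}*G_s=G_{2s-\alpha}$, it follows that
\[
|\omega|\le C\alpha^{-1/2}\big(K_{2\alpha,\,2s-\alpha}+G_{2\alpha}*|\nabla\theta|\big).
\]
Lemma \ref{wedge} now gives $\|\omega\|_{L^2}\le C\alpha^{-3/4}s^{-1/4}$. The integral of $\alpha^{-3/4}s^{-1/4}$ over $0<\alpha<s$ equals $4$. This proves the first bound.

Finally, for $\varepsilon>0$ write $v=(v-v_\varepsilon)+v_\varepsilon$. Since $\nabla v_\varepsilon$ is bounded, \eqref{two} gives $\limsup_{s\to0}|\mathcal D_s(v)|\le C\|v-v_\varepsilon\|_{L^2}$. Now let $\varepsilon\to0$.
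\end{proof}

\subsection{Renormalization and its consequences}
The extension of $\bu$ by zero is not divergence free across the moving surface. We use a reflection instead.

\begin{lem}\label{ext}
Let $(P,\bu,h)$ be a finite energy solution. The following hold for a.e.\ $t$.

$(i)$ We have $\int_{\Omega_{h_t}}\bu_t\cdot\nabla f=0$ for every locally Lipschitz $f$ which vanishes on the graph of $h_t$ over $\Omega_2$.

$(ii)$ The field $\bu_t$ has a divergence free extension $v$ to $\R^3$ with $\|v\|_{L^2}\le C\|\bu_t\|_{L^2(\Omega_{h_t})}$.
\end{lem}

\begin{proof}
Let $t$ be a Lebesgue point of the map $t\mapsto\sigma_{h_t}\bu_t\in L^1(\R^3)$, with $\bu_t\in L^2$. Write $h=h_t$.

Suppose $\psi\in C_c^1(\R^3)$ vanishes where $x'\in\Omega_2$ and $x_3>h(x')-\varepsilon$, for some $\varepsilon>0$. Since the height is continuous in time, $\int_{\Omega_{h_{t'}}}\psi$ is constant for $t'$ near $t$. So \eqref{wf} with $\beta=1$ gives $\int_{\Omega_h}\bu_t\cdot\nabla\psi=0$.

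For $f$ as in $(i)$, consider $f\,\zeta((h(x')-x_3)/\varepsilon)$, where $\zeta$ is smooth, $\zeta=0$ on $(-\infty,2]$ and $\zeta=1$ on $[3,\infty)$. After mollification and a cutoff at infinity this is an admissible $\psi$, so the identity holds for it. Because $|f|\le C(h-x_3)$ on $\Omega_h$, its gradient stays bounded there as $\varepsilon\to0$, and converges a.e.\ to $\nabla f$. This proves $(i)$.

The map $S(x)=(x',2h(x')-x_3)$ is bi-Lipschitz and preserves volume. It sends $\Omega_h$ onto $\{x'\in\Omega_2,\ h<x_3<2h\}$. For $x\in\Omega_h$ put
\[
v(x)=\bu_t(x),\qquad v(S(x))=-DS(x)\,\bu_t(x),
\]
and let $v=0$ elsewhere. For $\psi\in C_c^\infty(\R^3)$, part $(i)$ gives
\[
\int v\cdot\nabla\psi=\int_{\Omega_h}\bu_t\cdot\nabla(\psi-\psi\circ S)=0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Define the $\R^4$-valued functions
\[
\theta(t)=\sigma_{h_t}\,(1,\nabla P_t),\qquad f(t)=\sigma_{h_t}\,\big(0,J(\nabla P_t-x)\big).
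\]
Then \eqref{wf} for affine $\beta$ says that $\partial_t\theta+\nabla\cdot(\bu\otimes\theta)=f$ on all of $\R^3$.

We first check that $\theta(t)\in\mathcal C_L$, with $L$ independent of $t$. Let $\tilde q$ be a convex Lipschitz function of $x'$ which equals $q$ for $|x'|\le r$. Take
\[
\Psi_1=\max(P_t,\tilde q),\qquad \Psi_2=\dist(\cdot,\Omega_\infty).
\]
Both are convex and Lipschitz. Almost everywhere, $|\nabla\Psi_2|$ equals $0$ in $\Omega_\infty$ and $1$ outside. In $\Omega_{h_t}$ we have $\nabla\Psi_1=\nabla P_t$, so $\partial_3\Psi_1\le-\delta$. In $\Omega_\infty\setminus\Omega_{h_t}$ we have $\partial_3\Psi_1=0$ a.e. Hence
\[
\theta(t)=\zeta_0(x)\,\zeta_1(\partial_3\Psi_1)\,\zeta_2(|\nabla\Psi_2|^2)\,(1,\nabla\Psi_1)\quad\text{a.e.},
\]
where $\zeta_0,\zeta_1,\zeta_2$ are fixed smooth cutoff functions. We take $\zeta_0=1$ on $\Omega_H$, $\zeta_1=1$ on $[-1/\delta,-\delta]$, $\zeta_1(0)=0$, $\zeta_2(0)=1$ and $\zeta_2(1)=0$. Since $\nabla\Psi_1$ is bounded, this has the required form.

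Let $\beta\in C^2(\R^3)$ and $\Phi(y_0,y)=y_0\,\beta(y)$. Then
\[
\Phi(\theta)=\sigma_h\,\beta(\nabla P),\qquad\nabla\Phi(\theta)\cdot f=\sigma_h\,\nabla\beta(\nabla P)\cdot J(\nabla P-x).
\]
The function $\theta_s=G_s*\theta$ is smooth in $x$ and absolutely continuous in $t$. We multiply its equation by $V=\varphi\nabla\Phi(\theta_s)$ and integrate:
\begin{equation}\label{moll}
\int_0^T\!\!\int\Big[\Phi(\theta_s)\,\partial_t\varphi+(\bu\cdot\nabla V_s)\cdot\theta+V_s\cdot f\Big]dx\,dt+\int\Phi(\theta_s(0))\,\varphi(0)\,dx=0 .
\end{equation}
For a.e.\ $t$ we may replace $\bu$ in the second term by the extension $v$ of Lemma \ref{ext}, since $\theta$ vanishes outside the fluid. By Proposition \ref{comm}, as $s\to0$,
\[
\int(\bu\cdot\nabla V_s)\cdot\theta\,dx\to\int\Phi(\theta)\,v\cdot\nabla\varphi\,dx=\int_{\Omega_{h_t}}\beta(\nabla P_t)\,\bu\cdot\nabla\varphi\,dx .
\]
The left hand side is bounded by $C\|\bu_t\|_{L^2}$, which is integrable in $t$. The remaining terms in \eqref{moll} converge by dominated convergence. We obtain \eqref{wf} for $\beta\in C^2$, and then for $\beta\in C^1$ by approximation. So the solution is renormalized.

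Let $\gamma_t=(\mathrm{id}\times\nabla P_t)_\sharp\sigma_{h_t}$. Polynomials are dense in $C^1$ on compact sets, and they are sums of products $\varphi(x)\beta(y)$. So for all $g\in C^1(\R^6)$ we have, in the sense of distributions,
\begin{equation}\label{phase}
\frac{d}{dt}\int g\,d\gamma_t=\int\big(\bu\cdot\nabla_xg+J(y-x)\cdot\nabla_yg\big)\,d\gamma_t .
\end{equation}
Take $g=c$. Then $J(y-x)\cdot\nabla_yc=0$, and $\nabla_xc(x,\nabla P_t)=-\nabla(P_t-q)_+$ in $\Omega_{h_t}$. So the right hand side of \eqref{phase} vanishes by Lemma \ref{ext}$(i)$. This proves $(i)$. Taking $g$ independent of $x$ gives $(ii)$.

For $(iii)$ we use the superposition principle \cite{AC}. It states that a narrowly continuous curve of probability measures which solves a continuity equation, with a Borel velocity integrable against it, is the family of time marginals of a probability measure on integral curves. We apply it to \eqref{phase}.
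\end{proof}

\begin{proof}[Proof of Corollary \ref{ws}]
Take the random paths of Theorem \ref{rigid}$(iii)$ for the two solutions, and couple them so that $X_0=\bar X_0$. Then $Y_0=\bar Y_0$, and the third components of $Y_t$ and $\bar Y_t$ agree for all $t$. Put $e(t)=\E|Y_t-\bar Y_t|^2$. By \eqref{mono} and the convexity assumption,
\[
\tfrac\lambda2\,\E|X_t'-\bar X_t'|^2\le\E\big[(Y_t'-\bar Y_t')\cdot(X_t'-\bar X_t')\big].
\]
Hence $\E|X_t'-\bar X_t'|^2\le4\lambda^{-2}e(t)$. Therefore
\[
\dot e(t)=-2\,\E\big[(Y_t-\bar Y_t)\cdot J(X_t-\bar X_t)\big]\le4\lambda^{-1}e(t).
\]
So $e\equiv0$ and $\nu_t=\bar\nu_t$. Lemma \ref{static}$(i)$ finishes the proof.
\end{proof}

\subsection{A solution which does not conserve energy}
We now prove Theorem \ref{sharp}. In the example the potential has a conical singularity along the vertical axis, where particles with different values of $\nabla P$ are mixed. Its dual measure is carried by a curve.

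Let $(\varrho,\vartheta)$ be polar coordinates for $x'$, with unit vectors $e_\varrho,e_\vartheta$. Put
\[
n(\vartheta)=1+\varepsilon\cos2\vartheta,\qquad\kappa=n+n''=1-3\varepsilon\cos2\vartheta,
\]
\[
\Omega_2=\{\varrho<d(\vartheta)\},\qquad d(\vartheta)=\ell\sqrt{n(\vartheta)} .
\]
Fix $\varepsilon\in(0,\frac13)$ so small that $\partial\Omega_2$ has positive curvature. The scale $\ell>0$ will be chosen small. From now on $n$, $n'$ and $\kappa$ are evaluated at $\vartheta-t$. Define
\[
P_t=\varrho\,n-x_3+c_0(t),\qquad h=\varrho\,n-\tfrac12\varrho^2+c_0(t),
\]
where $c_0(t)$ is determined by $\int_{\Omega_2}h=1$. Since $|\Omega_2|=\pi\ell^2$, we have $h=(\pi\ell^2)^{-1}+O(\ell)$, which is positive for small $\ell$. The function $\varrho\,n$ is convex because $\kappa>0$. So $P_t$ is a state with height $h$. Its gradient $Y=n\,e_\varrho+n'e_\vartheta-e_3$ satisfies
\[
\partial_\varrho Y=0,\qquad\partial_\vartheta Y=\kappa\,e_\vartheta,\qquad\partial_tY=JY-\kappa\,e_\vartheta .
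\]

Define a horizontal field $v=v_\varrho e_\varrho+v_\vartheta e_\vartheta$ by
\[
v_\vartheta=\varrho-\frac{\varrho^2}{\kappa},\qquad
\varrho\,h\,v_\varrho=\Sigma:=\partial_\vartheta\int_\varrho^{d(\vartheta)}h\,v_\vartheta\,d\tilde\varrho+\int_\varrho^{d(\vartheta)}\tilde\varrho\,\partial_th\,d\tilde\varrho .
\]
Differentiating $\Sigma$ in $\varrho$ gives $\partial_th+\nabla\cdot(hv)=0$ for $\varrho>0$. On $\partial\Omega_2$ we have $d\,v_\varrho=d'\,v_\vartheta$, so $v$ is tangent to the wall. Put
\[
\bu=(v,\,-x_3\nabla\cdot v).
\]
The function $\Sigma$ is bounded, and $\nabla\cdot v=-(\partial_th+v\cdot\nabla h)/h$. Hence $|\bu|\le C/\varrho$.

Away from the axis, $\bu$ is smooth and divergence free, and it satisfies all the boundary conditions. Moreover
\[
(\partial_t+\bu\cdot\nabla)Y=JY+\Big(\frac{v_\vartheta}{\varrho}-1\Big)\kappa\,e_\vartheta=JY-\varrho\,e_\vartheta=J(Y-x).
\]
So \eqref{sg} and \eqref{bc} hold classically for $\varrho>0$.

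To check \eqref{wf}, we remove a thin cylinder around the axis and integrate by parts. As the radius tends to zero, the boundary term converges, up to sign, to
\[
\int_0^T\Big(\frac1{c_0(t)}\int_0^{c_0(t)}\varphi(t,0,0,x_3)\,dx_3\Big)\Big(\int_0^{2\pi}\Sigma|_{\varrho=0}\;\beta(Y)\,d\vartheta\Big)dt .
\]
The function $\Sigma|_{\varrho=0}$ is $\pi$-periodic in $\vartheta$, and its integral equals $\int_{\Omega_2}\partial_th=0$. Also $Y'$ changes sign under $\vartheta\mapsto\vartheta+\pi$, and $Y_3$ is constant. So the last factor vanishes for every affine $\beta$, and $(P,\bu,h)$ is a weak Eulerian solution.

Finally, the geostrophic energy is
\[
E(t)=\int_{\Omega_2}\Big(\frac h2\,|Y'-x'|^2+\frac{h^2}2\Big)dx'=\frac1{2\pi\ell^2}+\frac1{2|\Omega_2|}\int_{\Omega_2}\big(n^2+(n')^2\big)\,dx'+O(\ell).
\]
We have
\[
n^2+(n')^2=1+\tfrac52\varepsilon^2+2\varepsilon\cos2(\vartheta-t)-\tfrac32\varepsilon^2\cos4(\vartheta-t).
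\]
The mean over $\Omega_2$ of a function of $\vartheta$ is its integral against $(1+\varepsilon\cos2\vartheta)\,d\vartheta/2\pi$. Hence the mean of $n^2+(n')^2$ is $1+\frac52\varepsilon^2+\varepsilon^2\cos2t$. Therefore
\[
E(0)-E(\pi/2)=\varepsilon^2+O(\ell),
\]
which is positive for small $\ell$. \qed

\section{Appendix}

Here we record the corresponding results for a rigid boundary, which is the setting of \cite{BB,CF,ACDF2}. Let $\Omega\subset\R^3$ be bounded, open and convex, with volume one. A state is now a convex Lipschitz function on $\R^3$, identified with any other having the same gradient in $\Omega$. We use Definition \ref{weak} with $\Omega$ in place of $\Omega_{h_t}$, and with a ball in place of $\Lambda$.

\begin{thm}
$(i)$ Suppose $\Omega$ is uniformly convex, or is a vertical cylinder over a uniformly convex base. Let $\nu_0\le\mathcal L^2\otimes m$ be compactly supported, with $M=m(\R)<\infty$. Then there is a global renormalized weak Eulerian solution with
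\[
\operatorname*{ess\,sup}_{t>0}\int_\Omega|\bu_t|^2dx\le C(\Omega)\,(1+M).
\]
$(ii)$ For every bounded convex $\Omega$, Theorem \ref{rigid} holds for all finite energy solutions.
\end{thm}

\begin{proof}
Lemma \ref{static} is replaced by Brenier's theorem and the stability of optimal maps. We define $R$ by a maximum over $\overline\Omega$. Lemma \ref{dens} is unchanged, with $\Omega_2$ the horizontal projection of $\Omega$.

Steps 1 and 2 of Proposition \ref{key} are also unchanged. In Step 3 only the argument with enclosing balls is needed, and it gives $\dist(w,\Omega)\le C(\Omega)\tau^2$. In Step 4 we take $\phi(x)=\sup_{\tilde x\in\Omega}|\tilde x|^2-|x|^2$. The constants in these steps depend only on $\Omega$, so
\[
\int_\Omega|F(x)-x|^2dx\le C(\Omega)\,\tau^2(1+M).
\]
The passage to the limit in section 3.2 then proves $(i)$.

For $(ii)$, the extension of $\bu_t$ by zero is divergence free for a.e.\ $t$, and this replaces Lemma \ref{ext}. The function $\chi_\Omega\,(1,\nabla P_t)$ belongs to $\mathcal C_L$, with $\Psi_1=P_t$ and $\Psi_2=\dist(\cdot,\Omega)$. The rest of the proof of Theorem \ref{rigid} applies, with $P_t-q$ in place of $(P_t-q)_+$.
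\end{proof}

\begin{thebibliography}{99}

\bibitem{ACDF1} L. Ambrosio, M. Colombo, G. De Philippis, A. Figalli, \emph{Existence of Eulerian solutions to the semigeostrophic equations in physical space: the 2-dimensional periodic case}, Comm. Partial Differential Equations 37 (2012), 2209--2227.

\bibitem{ACDF2} L. Ambrosio, M. Colombo, G. De Philippis, A. Figalli, \emph{A global existence result for the semigeostrophic equations in three dimensional convex domains}, Discrete Contin. Dyn. Syst. 34 (2014), 1251--1268.

\bibitem{AC} L. Ambrosio, G. Crippa, \emph{Continuity equations and ODE flows with non-smooth velocity}, Proc. Roy. Soc. Edinburgh Sect. A 144 (2014).

\bibitem{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, 2008.

\bibitem{AT} L. Ambrosio, D. Trevisan, \emph{Well-posedness of Lagrangian flows and continuity equations in metric measure spaces}, Anal. PDE 7 (2014).

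\bibitem{BB} J.-D. Benamou, Y. Brenier, \emph{Weak existence for the semigeostrophic equations formulated as a coupled Monge--Amp\`ere/transport problem}, SIAM J. Appl. Math. 58 (1998), 1450--1461.

\bibitem{Ch} J. Cheng, \emph{Semigeostrophic equations in physical space with free upper boundary}, arXiv:1501.06949.

\bibitem{CET} P. Constantin, W. E, E. S. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. 165 (1994).

\bibitem{CGSW} G. Crippa, N. Gusev, S. Spirito, E. Wiedemann, \emph{Failure of the chain rule for the divergence of bounded vector fields}, arXiv:1412.2476.

\bibitem{CGLWZ} G. Cui, C. Gu, N. Q. Le, L. Wang, B. Zhou, \emph{Global H\"older estimates for linearized Monge--Amp\`ere equations in divergence form with applications to dual semigeostrophic equations and periodic homogenization}, arXiv:2610.02071.

\bibitem{CF} M. Cullen, M. Feldman, \emph{Lagrangian solutions of semigeostrophic equations in physical space}, SIAM J. Math. Anal. 37 (2006).

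\bibitem{CG} M. Cullen, W. Gangbo, \emph{A variational approach for the 2-dimensional semi-geostrophic shallow water equations}, Arch. Ration. Mech. Anal. 156 (2001).

\bibitem{CGKP} M. Cullen, D. Gilbert, T. Kuna, B. Pelloni, \emph{Free upper boundary value problems for the semi-geostrophic equations}, arXiv:1409.8560.

\bibitem{CKPW} M. Cullen, T. Kuna, B. Pelloni, M. Wilkinson, \emph{Cullen's stability principle and weak solutions of the free-surface semi-geostrophic equations}, arXiv:1811.03926.

\bibitem{DF} G. De Philippis, A. Figalli, \emph{$W^{2,1}$ regularity for solutions of the Monge--Amp\`ere equation}, Invent. Math. 192 (2013).

\bibitem{DL} R. J. DiPerna, P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989).

\bibitem{Fe} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{FT1} M. Feldman, A. Tudorascu, \emph{On the semi-geostrophic system in physical space with general initial data}, Arch. Ration. Mech. Anal. 218 (2015).

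\bibitem{FT2} M. Feldman, A. Tudorascu, \emph{The semi-geostrophic system: weak-strong uniqueness under uniform convexity}, Calc. Var. Partial Differential Equations 56 (2017).

\bibitem{Mc} R. J. McCann, \emph{A convexity principle for interacting gases}, Adv. Math. 128 (1997).

\bibitem{MS} C. Mooney, A. Sen, \emph{Regularity theory for the equation $\det(D^2u)=f(u)$ in two dimensions}, arXiv:2611.06978.

\bibitem{TW} N. S. Trudinger, X.-J. Wang, \emph{Hessian measures I}, Topol. Methods Nonlinear Anal. 10 (1997).

\end{thebibliography}

\end{document}
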